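\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsfonts}

\title{The sequences of widths for which slabs always cover the space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\veps}{\varepsilon}
\def\RR{\mathbb R}
\def\CC{\mathbb C}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
Let $d\geq 3$ and let $(w_n)$ be a sequence of positive numbers. We give a necessary and sufficient condition on $(w_n)$ ensuring that any slabs of $\mathbb R^d$ with these widths can be translated so as to cover the space. This answers a problem going back to Groemer and to Makai and Pach. The condition depends on the dimension: for $w_n=1/(n(\log\log n)^a)$, it reads $a\leq 1/d$. When it fails, almost every choice of directions prevents a covering. We also prove that $\varepsilon^{-1}\log(1/\varepsilon)$ is the exact order of the number of slabs of width $\varepsilon$ needed to guarantee a translative covering of the unit ball.
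\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq 1$. The slab (or plank) with direction $u\in S^{d-1}$, width $w>0$ and offset $t\in\RR$ is the set $\{x\in\RR^d;\ |\langle x,u\rangle-t|\leq w/2\}$. A family of slabs permits a translative covering of $E\subset\RR^d$ if one can change the offsets, keeping the directions and the widths, so that the union of the slabs contains $E$. We call a sequence $(w_n)$ of positive numbers \emph{$d$-covering} if every sequence of slabs of $\RR^d$ with widths $w_1,w_2,\dots$ permits a translative covering of $\RR^d$. A sequence which does not tend to zero is clearly $d$-covering, so we always assume that $w_n\to0$.

The problem of describing the $d$-covering sequences is the natural converse of Tarski's plank problem (see \cite{Gr81}, \cite{MP83} and \cite[Section 3.4]{BMP}). By Bang's theorem \cite{Bang}, the condition $\sum_n w_n=+\infty$ is necessary, and Makai and Pach conjectured that it is sufficient. The published sufficient conditions come from two methods.
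\begin{itemize}
\item Sweeping: the slabs are placed one after the other and the uncovered region is kept convex. In the plane, this shows that divergence is indeed sufficient (Makai and Pach \cite{MP83}, and independently Erd\H os and Straus, see \cite{Gr81}). For $d\geq3$, Groemer \cite{Gr81} obtained the sufficient condition $\sum_n w_n^{(d+1)/2}=+\infty$.
\item Volume estimates: each slab removes its share of what is still uncovered. Kupavskii and Pach \cite{KP17} proved in this way that a nonincreasing sequence is $d$-covering for every $d$ as soon as
\begin{equation}\label{EQKP}
\limsup_{n\to+\infty}\frac{w_1+\dots+w_n}{\log(1/w_n)}>0.
\end{equation}
\end{itemize}
The problem also has a finite form. Let $n_d(\veps)$ be the least integer $n$ such that any $n$ slabs of width $\veps$ permit a translative covering of the unit ball of $\RR^d$. For $d\geq 3$, the best published bounds are $c\veps^{-1}\leq n_d(\veps)\leq C\veps^{-1}\log(1/\veps)$, the second one being proved in \cite{KP17}. Conjecture 1 of the recent paper \cite{KP26} asserts that the lower bound is the true order.

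\medskip

In this paper we solve both problems. Our plan has a parallel in the work of Bayart \cite{Ba16} on common hypercyclic vectors, where a subset of $\RR^d$ has to be covered by sets whose sizes are dictated by a given sequence. Bayart cuts this sequence into consecutive blocks, each one carrying a prescribed part of a series, and he nests the blocks in a tree. He also proves his obstruction block by block, by showing that a large enough part of the set survives each block.

For slabs, we have the following picture. A block of total width $\Lambda$ covers a cube of side $\rho$, except for a proportion $e^{-c\Lambda/\rho}$ of it. What is left can be covered by the smaller cubes produced by later blocks, which are themselves completed by still later blocks, and so on. In contrast with \cite{Ba16}, the depth of the tree is not bounded and the places where we cut depend on the cubes produced further on. We shall see that this strategy succeeds whenever any strategy succeeds for all directions.

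Let us describe the resulting condition. The \emph{scale} of $t>0$ is $\nu(t)=\max(0,\lfloor\log_2(1/t)\rfloor)$, and the scale of a slab is that of its width. For $j\geq0$, we set
$$\Lambda_j=\sum_{n;\ \nu(w_n)=j}w_n .$$

\begin{definition}\label{DEFTHIN}
A \emph{profile} is an unbounded sequence $(H_j)_{j\geq0}$ such that $H_0=1$ and $0\leq H_{j+1}-H_j\leq1$ for all $j$. Its blocks and its radii are defined, for $k\geq 0$, by
$$B_k=\{j;\ 2^k\leq H_j<2^{k+1}\},\qquad \rho_k=2^{-k}\sum_{j\in B_k}\Lambda_j .$$
The sequence $(w_n)$ is \emph{$d$-thin} if there is a profile such that
\begin{equation}\label{EQTHIN}
\sum_{k;\ \rho_k>0}\rho_k^{\,d}\;2^{H_{\nu(\rho_k)}}<+\infty .
\end{equation}
\end{definition}

By random directions we mean independent directions, uniformly distributed on the sphere.

\begin{theorem}\label{THMMAIN}
Let $d\geq3$ and let $(w_n)$ be a sequence of positive numbers tending to zero. Then $(w_n)$ is $d$-covering if and only if it is not $d$-thin. Moreover, if it is $d$-thin, then slabs with widths $w_n$ and random directions almost surely do not permit a translative covering of $\RR^d$.
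\end{theorem}

The proof also gives an explicit recursion which produces a suitable profile whenever there is one (Remark \ref{REMALGO}). For most sequences, a simpler test is enough. Let
$$\veps_k=2^{-k}\sum_{2^k\leq j<2^{k+1}}\Lambda_j .$$
Condition (\ref{EQKP}) means that $(\veps_k)$ does not tend to zero.

\begin{corollary}\label{CORTEST}
Let $d\geq3$. If $\sum_k\veps_k^d=+\infty$, then $(w_n)$ is $d$-covering. If $\sum_k\veps_k^q<+\infty$ for some $q\in(0,d)$, then it is not. In particular, for $a\geq0$, the sequence
$$w_n=\frac1{n(\log\log n)^a},\qquad n\geq3,$$
is $d$-covering if and only if $a\leq1/d$.
\end{corollary}

Thus the true condition lies strictly between the one conjectured by Makai and Pach and (\ref{EQKP}), and no two dimensions $d\geq2$ have the same covering sequences. In the finite problem, it is the upper bound which is sharp.

\begin{theorem}\label{THMFINITE}
Let $d\geq3$. There exist $c,C>0$ such that, for all small $\veps>0$,
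$$c\,\veps^{-1}\log(1/\veps)\leq n_d(\veps)\leq C\,\veps^{-1}\log(1/\veps).$$
\end{theorem}

Section \ref{SECCOVER} contains the construction of the coverings. In Section \ref{SECRANDOM} we show that, when the directions are random, no choice of the offsets does noticeably better, locally, than independent offsets. The obstructions are deduced from this in Section \ref{SECOBS}. The last section contains examples and a consequence for common hypercyclic vectors.

From now on $d\geq3$, and $c,C$ denote positive constants depending only on $d$, which may change from line to line. Dyadic cubes are half-open, $Q=[0,1)^d$, $|E|$ is the volume of $E$ and $\#A$ is the cardinality of $A$.

\section{Construction of coverings}\label{SECCOVER}

\subsection{Slabs and cubes}
We start with three elementary facts.

\begin{lemma}\label{LEMTAIL}
Assume that the slabs $S_1,S_2,\dots$ permit a translative covering of $\RR^d$. Then, for any bounded set $E$ and any $n_0$, finitely many of the slabs $S_n$, $n\geq n_0$, permit a translative covering of $E$.
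\end{lemma}
\begin{proof}
Apply $x\mapsto x/2$ to a covering, then double the width of each slab without changing its offset. We get translates of the $S_n$ whose interiors cover $\RR^d$. A finite union of slabs has density zero, and so has its $R$-neighbourhood for any $R>0$. Hence the first $n_0$ slabs miss some translate of $\overline E$. We conclude by compactness.
\end{proof}

\begin{lemma}\label{LEMCUBES}
Let $X$ be a finite union of dyadic cubes of side $s$. Any finite family of dyadic cubes of side at most $s$ and of total volume at least $|X|$ can be translated so as to cover $X$. Consequently, dyadic cubes of side at most $1$ and of infinite total volume can be translated so as to cover $\RR^d$.
\end{lemma}
\begin{proof}
Place the cubes by decreasing size. At each step, the uncovered part of $X$ is a union of dyadic cubes of the current size. If it is not empty, we put the next cube on one of them. No volume is wasted, which gives the first assertion. For the second one, form infinitely many finite groups of total volume at least $1$.
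\end{proof}

Let $\theta$ be the largest power of $2$ not exceeding $1/(32d^{3/2})$, and let
$$\delta_k=2^{-4d2^k},\qquad k\geq0.$$
For $\rho>0$, let $\rho^*$ be the largest power of $2$ not exceeding $\min(\rho,1)$, and let $0^*=0$. The next lemma is a variant of \cite[Theorem 2]{KP17}, whose principle goes back to Rogers.

\begin{lemma}\label{LEMBLOCK}
Let $k,l\geq0$ be integers and consider finitely many slabs of scale at most $l$ and of total width $2^k\rho>0$. Let $R$ be a dyadic cube of side $\theta\rho^*$. The slabs can be translated so that the uncovered part of $R$ lies in a union $X$ of dyadic cubes of side $\theta2^{-l}$ with $|X|\leq\theta^d\delta_k^2$. In particular, if $2^{-dl}>\delta_k^2$, then $R$ is covered.
\end{lemma}
\begin{proof}
Let $u_i$ and $w_i$ be the directions and the widths. Since $w_i>2^{-l-1}$, a cube of side $\theta2^{-l}$ has diameter less than $w_i/2$. If $\rho^*\leq2^{-l}$, a single slab covers $R$. Otherwise, cut $R$ into dyadic cubes of side $\theta2^{-l}$. Choose the offsets $t_i$ independently, $t_i$ being uniform in the interval $\{\langle x,u_i\rangle;\ x\in R\}$, whose length is at most $\sqrt d\,\theta\rho$. The small cube with center $x$ lies in the $i$-th slab when $|\langle x,u_i\rangle-t_i|\leq w_i/4$, and this has probability at least $\min(1,w_i/(4\sqrt d\,\theta\rho))$. Hence it lies in none of the slabs with probability at most
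$$\exp\big(-2^k/(4\sqrt d\,\theta)\big)\leq\exp(-8d2^k)\leq\delta_k^2 .$$
The union $X$ of the small cubes lying in no slab has expected volume at most $|R|\delta_k^2\leq\theta^d\delta_k^2$.
\end{proof}

\subsection{Splitting the sequence of widths}\label{SECSPLIT}
Fix an integer $K\geq1$. We define integers $l_K,l_{K-1},\dots,l_0$, in this order, and we set $l_{-1}=-1$. As soon as $l_{m-1}$ and $l_m$ are known, we put
\begin{equation}\label{EQRHO}
\rho_m=2^{-m}\sum_{l_{m-1}<j\leq l_m}\Lambda_j ,
\end{equation}
and we call $m$-th block the family of the slabs whose scale lies in $(l_{m-1},l_m]$. For a set $P$ of such indices $m$ and an integer $l\geq0$, let
$$v_l(P)=\sum_{m\in P}\min(\rho_m^*,2^{-l})^d .$$
Let $0\leq k\leq K$ and suppose that $l_m$ is known for $k<m\leq K$. We set $R_k=\{m;\ k+2\leq m\leq K\}$ and
$$T_k(l)=2^{-dl}+v_l(R_k),\qquad l_k=\max\{l\geq0;\ T_k(l)\geq\delta_k\}.$$
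This makes sense because $T_k(0)\geq1$ and $T_k$ decreases to zero. Observe that these integers depend only on the widths and on $K$. We say that $k$ is \emph{deep} if $2^{-dl_k}\leq\delta_k^2$.

\begin{lemma}\label{LEMSPLIT}
Let $(S_n)$ be any sequence of slabs with widths $(w_n)$ and let $0\leq k\leq K$.
\begin{itemize}
\item[\bf (A)] We have $l_k\geq l_{k-1}+2^k$.
\item[\bf (B)] If $k$ is deep, there are finitely many pairwise disjoint finite subfamilies of $(S_n)$, made of slabs of scale greater than $l_k$, with the following property: each of them permits a translative covering of a dyadic cube of side at most $1$, and the total volume of these cubes is at least $\theta^d\delta_k/4$.
\end{itemize}
\end{lemma}
\begin{proof}
Assertion {\bf (A)} is clear for $k=0$. For $k\geq1$, we have $T_{k-1}(l)\leq T_k(l)+2^{-dl}\leq2T_k(l)$ and $T_k(l+1)\geq2^{-d}T_k(l)$. Therefore
$$T_k(l_{k-1}+2^k)\geq2^{-d2^k-1}\delta_{k-1}=2^{-3d2^k-1}\geq\delta_k ,$$
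which gives {\bf (A)}.

We next decide which blocks will complete the $k$-th one. By downward induction on $k$, we construct pairwise disjoint sets $A_k\subset\{m\in R_k;\ \rho_m>0\}$ such that
\begin{equation}\label{EQCONSUME}
v_l(A_k)\leq8\delta_k\,v_l(R_k)\ \textrm{ for }0\leq l\leq l_k,\qquad v_{l_k}(A_k)\geq\delta_k^2\ \textrm{ if $k$ is deep.}
\end{equation}
If $k$ is not deep, we take $A_k=\varnothing$. If $k$ is deep, let $P_k$ be the set of the $m\in R_k$ with $\rho_m>0$ which belong to no $A_{k'}$, $k'>k$. For $k'>k$, we have $l_k\leq l_{k'}$ and $R_{k'}\subset R_k$. Since $8\sum_{k'}\delta_{k'}\leq1/2$, the induction hypothesis gives
\begin{equation}\label{EQSTOCK}
v_{l_k}(P_k)\geq\frac12v_{l_k}(R_k)\geq\frac12(\delta_k-\delta_k^2)\geq\frac{\delta_k}4\geq\delta_k^2 .
\end{equation}
Order $P_k$ by nondecreasing values of $\rho_m^*$ and let $A_k$ be the shortest initial segment such that $v_{l_k}(A_k)\geq\delta_k^2$. Each term of this sum is at most $2^{-dl_k}\leq\delta_k^2$, so that $v_{l_k}(A_k)\leq2\delta_k^2$. For $l\leq l_k$, the ratio $\min(s,2^{-l})/\min(s,2^{-l_k})$ is a nondecreasing function of $s>0$. Since $A_k$ is an initial segment, it follows that
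$$v_l(A_k)\leq v_{l_k}(A_k)\,\frac{v_l(P_k)}{v_{l_k}(P_k)}\leq8\delta_k\,v_l(R_k).$$
This proves (\ref{EQCONSUME}).

Call the elements of $A_m$ the children of $m$. Each index has at most one parent, which is smaller than it, so we have defined a forest. Let $\mathcal S_m$ be the union of the blocks indexed by $m$ and by its descendants. We claim that, if $\rho_m>0$, then $\mathcal S_m$ permits a translative covering of a dyadic cube of side $\theta\rho_m^*$. We argue by downward induction and apply Lemma \ref{LEMBLOCK} to the $m$-th block, with $l=l_m$. If $m$ is not deep, the cube is covered. If $m$ is deep, there remains a union $X$ of dyadic cubes of side $\theta2^{-l_m}$ with $|X|\leq\theta^d\delta_m^2$. The families $\mathcal S_{m'}$, $m'\in A_m$, are pairwise disjoint and do not meet the $m$-th block. They cover cubes of side $\theta\min(\rho_{m'}^*,2^{-l_m})$, whose total volume is $\theta^dv_{l_m}(A_m)\geq|X|$. Lemma \ref{LEMCUBES} yields the claim.

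Finally, let $k$ be deep. No element of $P_k$ has a parent greater than $k$, hence none is a descendant of another. The families $\mathcal S_m$, $m\in P_k$, are thus pairwise disjoint, and {\bf (B)} follows from (\ref{EQSTOCK}).
\end{proof}

\subsection{Sequences which are not thin}

\begin{theorem}\label{THMCOVER}
If $(w_n)$ is not $d$-thin, then it is $d$-covering.
\end{theorem}
\begin{proof}
Write $l_k(K)$ for the integers defined above. Assume first that $\sup_Kl_k(K)=+\infty$ for some $k$, and fix any directions. When $l_k(K)$ is large, $k$ is deep. By Lemma \ref{LEMSPLIT}, every tail of our sequence of slabs then contains finitely many disjoint finite families covering dyadic cubes of total volume at least $\theta^d\delta_k/4$. We use this infinitely many times, with disjoint sets of slabs, and Lemma \ref{LEMCUBES} provides a covering of $\RR^d$.

It remains to show that $(w_n)$ is $d$-thin if $\sup_Kl_k(K)<+\infty$ for all $k$. By a diagonal argument, along some sequence of values of $K$, each $l_k(K)$ is eventually equal to an integer $l_k$. Define $\rho_m$ by (\ref{EQRHO}) with these limit values, and put
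$$H_j=2^k\left(1+\frac{j-l_{k-1}-1}{l_k-l_{k-1}}\right)\quad\textrm{for }l_{k-1}<j\leq l_k .$$
By {\bf (A)}, this is a profile. Its blocks are the intervals $(l_{k-1},l_k]$ and its radii are the $\rho_k$. Passing to the limit in $T_k(l_k+1)<\delta_k$, we find
$$2^{-d(l_k+1)}+\sum_{m\geq k+2}\min(\rho_m^*,2^{-l_k-1})^d\leq\delta_k .$$
Since $\min(\rho,1)\leq2\rho^*$, this implies
\begin{equation}\label{EQTAILS}
\sum_{m\geq0}\min(\rho_m,2^{-l_k-1})^d\leq(k+2+2^d)\delta_k .
\end{equation}
For $k=0$, this shows that $\nu(\rho_m)\in B_0$ for only finitely many $m$. If $\nu(\rho_m)\in B_{k+1}$, then $\rho_m\leq2^{-l_k-1}$ and $H_{\nu(\rho_m)}<2^{k+2}$. By (\ref{EQTAILS}), these values of $m$ contribute at most $(k+2+2^d)2^{(4-4d)2^k}$ to the series (\ref{EQTHIN}). This is summable in $k$.
\end{proof}

\section{Slabs with random directions}\label{SECRANDOM}

Unless otherwise specified, integrals and norms are taken on $Q$. We denote by $E_lf$ the function obtained by averaging $f$ on each dyadic cube of side $2^{-l}$ contained in $Q$. The normalized measure on $S^{d-1}$ is $\sigma$.

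\subsection{Integrals over hyperplanes}
Let $f$ be a bounded measurable function on $Q$, extended by zero, and let
$$Mf(u)=\operatorname*{ess\,sup}_{t\in\RR}\left|\int_{\langle x,u\rangle=t}f\right| ,$$
the integral being taken with respect to the surface measure. The map $M$ is sublinear and $Mf\leq C\|f\|_\infty$. If $h$ is the indicator function of a union of slabs with direction $u$ and total width $w$, then $|\int hf|\leq wMf(u)$. That $Mf$ is controlled by the Fourier transform when $d\geq3$ is a classical observation (see Falconer \cite{Fa80} and Oberlin and Stein \cite{OS82}). We need it in two forms.

\begin{lemma}\label{LEMRADON}
Let $f$ be as above and let $l\geq0$. Then
\begin{equation}\label{EQRADON1}
\int_{S^{d-1}}M(f-E_lf)\,d\sigma\leq C2^{-l/5}\|f\|_\infty .
\end{equation}
If moreover $f\geq0$ and $a=\int f$, then
\begin{equation}\label{EQRADON2}
\int_{S^{d-1}}Mf\,d\sigma\leq C2^la+Ca^{1/2}\sum_{m\geq l}2^{m(1-d/2)}\|E_mf\|_\infty^{1/2}.
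\end{equation}
\end{lemma}
\begin{proof}
Let $\hat g(\xi)=\int g(x)e^{-2i\pi\langle x,\xi\rangle}dx$. The Fourier transform of $t\mapsto\int_{\langle x,u\rangle=t}g$ is $\tau\mapsto\hat g(\tau u)$. Hence $Mg(u)\leq\int_\RR|\hat g(\tau u)|d\tau$ and, in polar coordinates,
$$\int_{S^{d-1}}Mg\,d\sigma\leq C\int_{\RR^d}|\hat g(\xi)|\,|\xi|^{1-d}d\xi .$$
Take first $g=f-E_lf$. It has mean zero on each dyadic cube of side $2^{-l}$, so that $|\hat g(\xi)|\leq C2^{-l}|\xi|\,\|f\|_\infty$. For $R\geq1$, the ball $|\xi|\leq R$ contributes at most $C2^{-l}R^2\|f\|_\infty$. By the Cauchy-Schwarz inequality and Plancherel's theorem, its complement contributes at most $CR^{1-d/2}\|g\|_2\leq CR^{-1/2}\|f\|_\infty$. The choice $R=2^{2l/5}$ gives (\ref{EQRADON1}).

Take now $g=f\geq0$. The ball $|\xi|\leq2^l$ contributes at most $C2^la$. Let $\phi_m$ be the uniform probability density on the cube of side $2^{-m-2}$ centered at $0$. We have $\hat\phi_m\geq(2/\pi)^d$ on $\{|\xi|\leq2^{m+1}\}$ and $f*\phi_m\leq8^d\|E_mf\|_\infty$. Thus
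$$\int_{|\xi|\leq2^{m+1}}|\hat f|^2\leq C\int_{\RR^d}(f*\phi_m)^2\leq Ca\|E_mf\|_\infty .$$
We get (\ref{EQRADON2}) from the Cauchy-Schwarz inequality on each shell $2^m<|\xi|\leq2^{m+1}$.
\end{proof}

For the rest of this section, $j$ is an integer which is large in terms of $d$, and
$$w=2^{-j},\qquad\gamma=\frac1{10d},\qquad\ell=\ell(j)=\lfloor\gamma j\rfloor,\qquad r=2^{-\ell}.$$
Thus $w^\gamma\leq r\leq2w^\gamma$ and $r^{-d}\leq w^{-1/10}$. We write $\bar f=E_\ell f$, and $\mathcal G$ is the set of the functions $G:Q\to[-1,1]$ which are constant on the dyadic cubes of side $r$. We consider slabs indexed by a finite set $N$, with random directions $u_i$ and given widths $w_i$ such that
\begin{equation}\label{EQSETTING}
\frac w2<w_i\leq1,\qquad\sum_{i\in N}w_i\leq j .
\end{equation}
In particular $\#N\leq2j/w$. We set $J=\{i\in N;\ w_i\leq w\}$ and $\Lambda=\sum_{i\in J}w_i$.

\begin{lemma}\label{LEMLLN}
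With probability at least $1-w$, every real function $f$ such that $f=\bar f$ satisfies
\begin{equation}\label{EQLLN}
\sum_{i\in J}w_iMf(u_i)\leq\Lambda\int_{S^{d-1}}Mf\,d\sigma+w^{1/8}\|f\|_1 .
\end{equation}
\end{lemma}
\begin{proof}
Fix $f\in\mathcal G$. Since $\sum_Jw_i^2\leq jw$, Hoeffding's inequality shows that the left-hand side exceeds its mean by more than $w^{1/4}$ with probability at most $\exp(-cw^{-1/2}/j)$. At most $(3/w)^{w^{-1/10}}$ elements of $\mathcal G$ take their values in $w\mathbb Z$. So, with probability at least $1-w$, this deviation occurs for none of them. Rounding an arbitrary $f\in\mathcal G$ changes the sum and its mean by at most $Cjw$. By homogeneity, we get (\ref{EQLLN}) with the error term $2w^{1/4}\|f\|_\infty$, and $\|f\|_\infty\leq w^{-1/10}\|f\|_1$.
\end{proof}

\subsection{A Poisson law for all offsets}
If the offsets were independent and slowly varying in law, the slabs indexed by $J$ would spare a proportion close to $e^{-\lambda}$ of a cube of side $r$, where $\lambda$ is their mean multiplicity in this cube. We show that this remains true, on average over the cubes, when the offsets are chosen with full knowledge of the directions.

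For later use we allow two translates of each slab. In this subsection, $h_i$ is therefore the indicator function of the union of two slabs, possibly equal, with direction $u_i$ and width $w_i$. If $\alpha_{im}$ is the sine of the angle between $u_i$ and $u_m$, then, whatever the offsets,
\begin{equation}\label{EQGEOM}
\int h_i\leq Cw_i,\qquad\bar h_i\leq\frac{Cw_i}r,\qquad\int h_ih_m\leq Cw_i\min\left(1,\frac{w_m}{\alpha_{im}}\right).
\end{equation}
For a measurable function $\chi:Q\to[0,1]$, we define
$$\Delta(\chi)=\sup\left|\int\chi G\prod_{i\in N\setminus J}(1-h_i)\left(\prod_{i\in J}(1-h_i)-\exp\Big(-\sum_{i\in J}\bar h_i\Big)\right)\right| ,$$
the supremum being taken over all the offsets and all $G\in\mathcal G$. It is a lower semicontinuous function of the directions and of $\chi\in L^1$, and it is bounded by $1$.

\begin{proposition}\label{PROPPOISSON}
There exists $\kappa_0>0$, depending only on $d$, such that $\mathbb E\,\Delta(\chi)\leq w^{\kappa_0}$ for every nonrandom $\chi$.
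\end{proposition}

There are too many offsets for a union bound. We shall show that a large discrepancy would allow a small sample of slabs to predict the directions of many others. This is the philosophy of the container method (\cite{BMS15}, \cite{ST15}), and the sampling is reminiscent of an argument of Katz and Trevisan \cite{KT00}. The return from small samples to the whole family is made by analytic continuation, a device used for population recovery by Moitra and Saks \cite{MS13}.

\begin{proof}
Let $\eta=w^{\gamma/30}$, $p_0=\gamma/4000$ and $I=\{i\in N;\ w_i\leq w^{1/2}\}$. Then $J\subset I$ and $\#(N\setminus I)\leq jw^{-1/2}$.

\smallskip
\noindent\emph{Step 1: two unlikely events.} Let $\mathcal B_1$ be the event
$$\sum_{i,m\in I,\ i\neq m}\left(\frac{w_m}{\alpha_{im}}\right)^{3/2}>w^{-7/8}.$$
Since $d\geq3$, the expectation of $\alpha_{im}^{-3/2}$ is finite. The above sum has expectation at most $C\#N\cdot jw^{1/4}\leq Cj^2w^{-3/4}$, so that $\mathbb P(\mathcal B_1)\leq Cj^2w^{1/8}$.

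For $X\subset I$, let $\mathcal F_X$ be the set of all the functions
$$f=\chi G\prod_{i\in N\setminus I}(1-ph_i)\prod_{i\in X}(1-h_i),$$
where $G\in\mathcal G$, $p\in[0,1]$ and the offsets are arbitrary. Let $\mathcal B_2$ be the event that there exist disjoint sets $X,Y\subset I$, a function $f\in\mathcal F_X$ and offsets for the indices in $Y$ such that
$$\#Y\geq\frac{\eta^2}w,\qquad\#X\leq16p_0\#Y,\qquad\left|\int h_i(f-\bar f)\right|\geq\frac{\eta w_i}2\ \textrm{ for all }i\in Y.$$
We claim that $\mathbb P(\mathcal B_2)\leq w$. Fix $b=\#Y\geq\eta^2/w$. We may assume that the offsets lie in $[-d-1,d+1]$, since a slab whose offset has modulus at least $d+1$ misses $Q$. The function $f$ is described by its offsets, by $p$ and by the values of $G$. The number of these parameters is
$$2\#X+2\#(N\setminus I)+1+r^{-d}\leq33p_0b .$$
Round each of them towards zero to a multiple of $w^4$, which leaves at most $w^{-5}$ possibilities for each. We get $g\in\mathcal F_X$ with $\|f-g\|_1\leq C(\#N+1)w^4\leq w^2$. For $i\in Y$, we then have $|\int h_i(g-\bar g)|\geq\eta w_i/4$, whence
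\begin{equation}\label{EQPREDICT}
M(g-\bar g)(u_i)\geq\eta/8 .
\end{equation}
This condition no longer involves the offsets of the indices in $Y$. Once $X$, $Y$ and the rounded parameters are fixed, $g$ depends only on directions whose indices are outside $Y$. Conditionally on these, (\ref{EQRADON1}) and Markov's inequality show that (\ref{EQPREDICT}) holds for all $i\in Y$ with probability at most $(Cr^{1/5}/\eta)^b$. There are at most $(e\#N/b)^b\leq(2ej\eta^{-2})^b$ choices for $Y$, at most $(\#N+1)^{16p_0b}\leq w^{-32p_0b}$ choices for $X$, and at most $w^{-165p_0b}$ choices for the rounded parameters. Thus this value of $b$ contributes at most
$$\big(Cj\eta^{-3}w^{\gamma/5-200p_0}\big)^b=\big(Cjw^{\gamma/20}\big)^b\leq2^{-b}.$$
The claim follows by summing over $b\geq\eta^2/w$.

\smallskip
We now fix directions outside $\mathcal B_1\cup\mathcal B_2$, as well as offsets and $G\in\mathcal G$, and we consider the polynomial
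$$\Phi(z)=\int\chi G\prod_{i\in N\setminus J}(1-zh_i)\left(\prod_{i\in J}(1-zh_i)-\prod_{i\in J}(1-z\bar h_i)\right).$$
In the next two steps we prove that
\begin{equation}\label{EQSMALLP}
|\Phi(p)|\leq2\eta j\quad\textrm{for all }p\in(0,p_0].
\end{equation}
Suppose that this fails for some $p$. Replacing $G$ by $-G$ if necessary, we have $\Phi(p)>2\eta j$.

\smallskip
\noindent\emph{Step 2: a subfamily in which many slabs matter.} For $A\subset I$, let
$$\Pi(A)=\int\chi G\prod_{i\in(N\setminus I)\cup A}(1-ph_i)\prod_{i\in I\setminus A}(1-p\bar h_i),\qquad Z(A)=\Pi(A)-\Pi(A\setminus J),$$
and let $\partial_i\Pi(A)=\Pi(A)-\Pi(A\setminus\{i\})$. We have $Z(I)=\Phi(p)$. Moreover $|\partial_i\Pi(A)|\leq Cw_i$ by (\ref{EQGEOM}), so that $|Z(A)|\leq Cw\#A$.

Choose $A\subset I$ maximizing $Z(A)-\eta\sum_{i\in A}w_i$. Comparing $A$ with $I$, we get $Z(A)\geq\eta j$, hence $\#A\geq4\eta^2/w$. Comparing $A$ with $A\setminus\{i\}$, we get
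$$\partial_i\Pi(A)-\partial_i\Pi(A\setminus J)\geq\eta w_i\quad\textrm{for all }i\in A.$$
For each $i\in A$, one of these two terms has modulus at least $\eta w_i/2$, and the second one vanishes if $i\in J$. Hence there are $A'\in\{A,A\setminus J\}$ and $Y_0\subset A'$ such that
$$\#Y_0\geq\frac{\#A}2\geq\frac{2\eta^2}w,\qquad|\partial_i\Pi(A')|\geq\frac{\eta w_i}2\ \textrm{ for all }i\in Y_0 .$$

\smallskip
\noindent\emph{Step 3: sampling.} Let $X$ be a random subset of $A'$, each element being kept independently with probability $p$. In this step, expectations refer to $X$ only. Put
$$f_X=\chi G\prod_{i\in I\setminus A'}(1-p\bar h_i)\prod_{i\in N\setminus I}(1-ph_i)\prod_{i\in X}(1-h_i),\qquad\zeta_i=\int(h_i-\bar h_i)f_{X\setminus\{i\}} .$$
Since $G\prod_{I\setminus A'}(1-p\bar h_i)$ belongs to $\mathcal G$, we have $f_X\in\mathcal F_X$. For $i\in Y_0$, independence gives $\partial_i\Pi(A')=-p\,\mathbb E\zeta_i$, so that $|\mathbb E\zeta_i|\geq\eta w_i$.

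Adding an index $m\neq i$ to $X$, or removing it, changes $\zeta_i$ by at most $\int(h_i+\bar h_i)h_m$. By the Efron-Stein inequality, the variance of $\zeta_i$ is at most the sum over $m$ of the squares of these bounds. Using (\ref{EQGEOM}), the inequality $\min(1,x)^2\leq x^{3/2}$ and the fact that $\mathcal B_1$ does not occur, we find
\begin{align*}
\sum_{i\in Y_0}\frac{\operatorname{Var}\zeta_i}{w_i^2}&\leq C\sum_{i,m\in I,\ i\neq m}\left(\Big(\frac{w_m}{\alpha_{im}}\Big)^{3/2}+\frac{w_m^2}{r^2}\right)\\
&\leq Cw^{-7/8}+Cj^2w^{-1/2-2\gamma}\leq Cw^{-7/8}.
\end{align*}
Let $Y_1=\{i\in Y_0;\ |\zeta_i|<\eta w_i/2\}$. By Chebyshev's inequality,
$$\mathbb E\#Y_1\leq C\eta^{-2}w^{-7/8}\leq\#Y_0/16 .$$
We also have $\mathbb E\#X\leq2p_0\#Y_0$. By Markov's inequality, there is a choice of $X$ such that $\#Y_1\leq\#Y_0/4$ and $\#X\leq8p_0\#Y_0\leq\#Y_0/4$. Let $Y=Y_0\setminus(X\cup Y_1)$. Then $\#Y\geq\#Y_0/2\geq\eta^2/w$ and $\#X\leq16p_0\#Y$. Since $E_\ell$ is self-adjoint, every $i\in Y$ satisfies
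$$\left|\int h_i(f_X-\overline{f_X})\right|=|\zeta_i|\geq\frac{\eta w_i}2 .$$
This means that $\mathcal B_2$ occurs, a contradiction. So (\ref{EQSMALLP}) holds.

\smallskip
\noindent\emph{Step 4: analytic continuation.} If $|z-1|\leq1$ and $0\leq h\leq1$, then $|1-zh|=|(1-h)+h(1-z)|\leq1$. Thus $|\Phi|\leq2$ on this disk. Let $\omega>0$ be the harmonic measure at the point $1$ of the segment $[p_0/2,p_0]$ in the domain $\{|z-1|<1\}\setminus[p_0/2,p_0]$. It depends only on $d$. Since $\log|\Phi|$ is subharmonic, (\ref{EQSMALLP}) gives
$$|\Phi(1)|\leq2^{1-\omega}(2\eta j)^\omega=2(\eta j)^\omega .$$
Finally, $|\prod_J(1-\bar h_i)-\exp(-\sum_J\bar h_i)|\leq\sum_J\bar h_i^2$, and the integral of this sum is at most $Cjw/r$ by (\ref{EQGEOM}). Altogether,
$$\mathbb E\,\Delta(\chi)\leq2(\eta j)^\omega+Cjw^{1-\gamma}+Cj^2w^{1/8}+w ,$$
and we may take $\kappa_0=\gamma\omega/60$.
\end{proof}

\subsection{Passing to smaller cubes}
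The exact criterion requires information on cubes which are hardly larger than the widths. The second translate was introduced for this purpose. From now on, $h_i$ is the indicator function of a single slab. We set $\kappa=\min(\kappa_0/4,1/16)$ and
$$\lambda=\sum_{i\in J}\bar h_i,\qquad V=\prod_{i\in N\setminus J}(1-h_i),\qquad U=\prod_{i\in J}(1-h_i),\qquad D=V(U-e^{-\lambda}).$$

\begin{corollary}\label{CORRANDOM}
With probability at least $1-2^{-\kappa j}$, the conclusion of Lemma \ref{LEMLLN} holds and, for all offsets and all integers $l$ with $\ell\leq l\leq j$,
\begin{equation}\label{EQFINE}
\|E_lD\|_2\leq2^{-\kappa j}+C(\Lambda2^{l-j})^{1/2}.
\end{equation}
\end{corollary}
\begin{proof}
For $y\in W_l=[-2^{-l},2^{-l}]^d$, write $g^y(x)=g(x+y)$, and let $\chi_{l,y}$ be the indicator function of the set of the $x\in Q$ such that $x$ and $x+y$ lie in the same dyadic cube of side $2^{-l}$. Then
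$$\|E_lD\|_2^2=2^{ld}\int_{W_l}\left(\int\chi_{l,y}DD^y\right)dy .$$
On the set where $\chi_{l,y}=1$ we have $\lambda^y=\lambda$, because $l\geq\ell$. Hence, on this set,
$$DD^y=VV^y\big(UU^y-e^{-\lambda}U-e^{-\lambda}U^y+e^{-2\lambda}\big).$$
Observe that $h_i^y$ is the indicator function of a translate of the $i$-th slab. Put $\lambda'=\sum_JE_\ell(h_i^y)$ and $\mu=\sum_JE_\ell(h_ih_i^y)$, so that $0\leq\mu\leq\lambda$. We apply the definition of $\Delta(\chi_{l,y})$ three times. For $i\notin J$ we always use both translates. For $i\in J$ we use successively both translates with $G=1$, the first one with $G=e^{-\lambda}$, and the second one with $G=e^{-\lambda}$. At the cost of an error $3\Delta(\chi_{l,y})$ in the integral, this replaces the above parenthesis by
$$e^{-\lambda-\lambda'+\mu}-e^{-2\lambda}-e^{-\lambda-\lambda'}+e^{-2\lambda}=e^{-\lambda-\lambda'+\mu}(1-e^{-\mu})\in[0,\mu].$$
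Therefore $\int\chi_{l,y}DD^y\leq3\Delta(\chi_{l,y})+\sum_J\int h_ih_i^y$. For $i\in J$, the integral $\int h_ih_i^y$ is at most $Cw_i$, and it vanishes unless $|\langle y,u_i\rangle|\leq w$. The latter condition holds on a proportion at most $C2^{l-j}$ of $W_l$. We obtain
$$\|E_lD\|_2^2\leq3\cdot2^{ld}\int_{W_l}\Delta(\chi_{l,y})\,dy+C\Lambda2^{l-j}.$$
The first term does not depend on the offsets. By Proposition \ref{PROPPOISSON} and Fubini's theorem, its expectation is at most $Cw^{\kappa_0}$. So the probability that it exceeds $w^{2\kappa}$ for some $l\leq j$ is at most $Cjw^{\kappa_0/2}$. We conclude since $w+Cjw^{\kappa_0/2}\leq w^\kappa$.
\end{proof}

\section{Obstructions to translative coverings}\label{SECOBS}

\subsection{Slabs of equal width}

\begin{proof}[Proof of Theorem \ref{THMFINITE}]
Up to dilations depending only on $d$, we may replace the ball by any fixed cube. The upper bound, due to Kupavskii and Pach, is then contained in Lemma \ref{LEMBLOCK}: take $l=\nu(\veps)$, $l\leq2^k<2l$ and $\rho\geq1$.

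For the lower bound, let $j=\nu(\veps)$ and consider $n$ slabs of width $\veps$ with random directions, where $n\veps\leq c_0j$ and $0<c_0\leq1$. We are in the setting (\ref{EQSETTING}) with $N=J$. By Proposition \ref{PROPPOISSON}, $\Delta(1)\leq2^{-\kappa_0j/2}$ with probability at least $1-2^{-\kappa_0j/2}$. On this event, Jensen's inequality and (\ref{EQGEOM}) show that, for all offsets, the uncovered part of $Q$ has volume
$$\int U\geq\int e^{-\lambda}-2^{-\kappa_0j/2}\geq e^{-Cc_0j}-2^{-\kappa_0j/2}.$$
This is positive if $c_0$ is small enough in terms of $d$.
\end{proof}

\begin{question}
Does $\veps\,n_d(\veps)/\log(1/\veps)$ have a limit as $\veps$ tends to $0$? Can the lower bound be obtained with explicit directions?
\end{question}

\subsection{Thin sequences}
Together with Theorem \ref{THMCOVER}, the next statement gives Theorem \ref{THMMAIN}.

\begin{theorem}\label{THMOBS}
Let $(w_n)$ be $d$-thin. Almost surely, slabs with widths $w_n$ and random directions do not permit a translative covering of $\RR^d$.
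\end{theorem}

What survives from one block to the next will be a density rather than an interval. We normalize it like the martingales of random covering (see \cite{Ka85}) and we prevent it from becoming too large, in the spirit of the distortion method for covering systems \cite{BBMST}.

\begin{proof}
Let $(H_j)$ be a profile satisfying (\ref{EQTHIN}), with blocks $B_k$ and radii $\rho_k$. Then $\rho_k\to0$, so that $\Lambda_0+\dots+\Lambda_j=o(H_j)$, and $H_j\leq j+1$. For large $j$, the slabs of width at most $1$ and of scale at most $j$ therefore satisfy (\ref{EQSETTING}), and $J$ is then the set $J_j=\{n;\ \nu(w_n)=j\}$. By the Borel-Cantelli lemma, almost surely, the conclusions of Corollary \ref{CORRANDOM} hold for all large $j$. We fix such directions and we assume that the slabs permit a translative covering of $\RR^d$.

Let $k_0$ be large and let $j_0=\min B_{k_0}$. All the conditions imposed below on $k_0$ are independent of the offsets. To begin with, we ask that, for $j\geq j_0$, Corollary \ref{CORRANDOM} applies and $\Lambda_j\leq H_j$. By Lemma \ref{LEMTAIL}, we can cover $Q$ by translates of finitely many slabs whose scales lie in some interval $[j_0,j_1]$. We move all the other slabs away from $Q$, and we denote by $h_n$ the resulting indicator functions on $Q$.

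\smallskip
\noindent\emph{Step 1: a stopped density.} Let $\beta=(\kappa\log2)/2$ and, for $j\geq0$,
$$\lambda_j=\sum_{n\in J_j}E_{\ell(j)}h_n,\qquad L_j=\lambda_0+\dots+\lambda_j,\qquad V_j=\prod_{n;\ \nu(w_n)\leq j}(1-h_n),$$
$$\Gamma_j=\{x\in Q;\ L_i(x)\leq\beta H_i\textrm{ for all }i\leq j\}.$$
We set $F_0=1$ and, for $j\geq1$, $F_j=e^{L_j}V_j$ on $\Gamma_j$ and $F_j=F_{j-1}$ outside $\Gamma_j$. Then $0\leq F_j\leq2^{\kappa H_j/2}$ and
$$F_j-F_{j-1}=\mathbf 1_{\Gamma_j}e^{L_j}\big(V_j-e^{-\lambda_j}V_{j-1}\big).$$
This difference vanishes unless $j_0\leq j\leq j_1$. Let $F=F_{j_1}$. Since $V_{j_1}=0$, the function $F$ vanishes on $\Gamma_{j_1}$. If $x\notin\Gamma_{j_1}$, there are $k$ and $j\in B_k$ such that $L_j(x)>\beta2^k>\sum_{k'\leq k}\beta2^{k'-1}$. It follows that
\begin{equation}\label{EQSUPPORT}
\{F\neq0\}\subset\bigcup_{k\geq k_0}\Omega_k,\qquad\textrm{where }\Omega_k=\Big\{\sum_{j\in B_k}\lambda_j>\beta2^{k-1}\Big\}.
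\end{equation}

Let $j\geq j_0$ and $0\leq l\leq j$. The factor $\mathbf 1_{\Gamma_j}e^{L_j}$ is constant on the dyadic cubes of side $2^{-\ell(j)}$ and is bounded by $2^{\kappa H_j/2}$. The other factor of $F_j-F_{j-1}$ is the function $D$ of Corollary \ref{CORRANDOM}. With $l'=\max(l,\ell(j))$, inequality (\ref{EQFINE}) gives
\begin{align*}
\|E_l(F_j-F_{j-1})\|_2&\leq2^{\kappa H_j/2}\big(2^{-\kappa j}+C(H_j2^{l'-j})^{1/2}\big)\\
&\leq C2^{-\kappa j/2}+C2^{H_l/16}2^{(l-j)/4}.
\end{align*}
In the last line we used $\kappa\leq1/16$, $\ell(j)\leq j/30$, $H_j\leq j+1$ and $H_j\leq H_l+j-l$. Taking $l=0$ and summing over $j\geq j_0$, we see that $|\int F-1|\leq1/2$ if $k_0$ is large. Writing $F=F_l+\sum_{j>l}(F_j-F_{j-1})$, we also get a bound at every level. To sum up,
\begin{equation}\label{EQENERGY}
\int F\geq\frac12,\qquad\|E_lF\|_2^2\leq C2^{H_l/8}\ \textrm{ for all }l\geq0 .
\end{equation}

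\smallskip
\noindent\emph{Step 2: removing the heavy cubes.} For $m\geq0$, let $b_m=\max B_m$ and let $O_m$ be the set where $E_{b_m}F>C_02^{2^m/2}$. By (\ref{EQENERGY}),
$$\int_{O_m}F=\int_{O_m}E_{b_m}F\leq\frac{\|E_{b_m}F\|_2^2}{C_02^{2^m/2}}\leq\frac C{C_0}2^{-2^m/4}.$$
Choose $C_0$, depending only on $d$, so that these bounds add up to at most $1/4$. Let $F'$ be equal to $0$ on $\bigcup_mO_m$ and to $F$ elsewhere. Then $E_{b_m}F'\leq C_02^{2^m/2}$ everywhere, and the same bound holds for $E_lF'$ when $l\in B_m$. Hence
\begin{equation}\label{EQFROSTMAN}
\int F'\geq\frac14,\qquad\|E_lF'\|_\infty\leq C_02^{H_l/2}\ \textrm{ for all }l\geq0 .
\end{equation}

\smallskip
\noindent\emph{Step 3: the mass lost in one block.} Let $k\geq k_0$. If $\rho_k=0$, then $\Omega_k$ is empty. Otherwise, put $f=F'\mathbf 1_{\Omega_k}$ and $a=\int f$. For $j\in B_k$, let $f_j=E_{\ell(j)}f$. By (\ref{EQLLN}),
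$$\int f\lambda_j=\sum_{n\in J_j}\int f_jh_n\leq\Lambda_j\int_{S^{d-1}}Mf_j\,d\sigma+2^{-j/8}a .$$
We have $\int f_j=a$ and $\|E_mf_j\|_\infty\leq\|E_mf\|_\infty\leq C_02^{H_m/2}$ for all $m$. Since $H_m\leq H_l+m-l$ for $m\geq l$ and $1-d/2+1/4<0$, inequality (\ref{EQRADON2}) yields, for every $l\geq0$,
$$\int_{S^{d-1}}Mf_j\,d\sigma\leq C_1\big(2^la+a^{1/2}2^{l(1-d/2)+H_l/4}\big),$$
where $C_1\geq1$ depends only on $d$. On the other hand, $\beta2^{k-1}a\leq\sum_{j\in B_k}\int f\lambda_j$ by the definition of $\Omega_k$. Dividing by $2^k$, we get
$$\frac{\beta a}2\leq C_1\rho_k\big(2^la+a^{1/2}2^{l(1-d/2)+H_l/4}\big)+a\sum_{j\geq j_0}2^{-j/8}.$$
We take $k_0$ so large that $\sum_{j\geq j_0}2^{-j/8}\leq\beta/8$ and that $C_1\rho_k\leq\beta/8$ for all $k\geq k_0$. Let $l\geq0$ be the largest integer such that $C_1\rho_k2^l\leq\beta/8$. Then $\rho_k\leq2^{-l}\leq C\rho_k$, and in particular $l\leq\nu(\rho_k)$. The two terms which are linear in $a$ can be absorbed in the left-hand side, and we find
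$$\int_{\Omega_k}F'=a\leq C\rho_k^2\,2^{l(2-d)}2^{H_l/2}\leq C\rho_k^{\,d}\,2^{H_{\nu(\rho_k)}}.$$

Summing over $k$ and using (\ref{EQSUPPORT}) and (\ref{EQFROSTMAN}), we arrive at
$$\frac14\leq C\sum_{k\geq k_0;\ \rho_k>0}\rho_k^{\,d}\,2^{H_{\nu(\rho_k)}} .$$
Since $C$ does not depend on $k_0$, this contradicts (\ref{EQTHIN}) when $k_0$ is large.
\end{proof}

\begin{remark}\label{REMALGO}
The criterion can be stated without a quantifier on profiles. By Theorem \ref{THMOBS}, the two cases in the proof of Theorem \ref{THMCOVER} have incompatible conclusions. Thus $(w_n)$ is $d$-covering if and only if the integers $l_k(K)$ of Section \ref{SECSPLIT} satisfy $\sup_Kl_k(K)=+\infty$ for some $k$.
\end{remark}

\section{Examples}

\subsection{An explicit test}

\begin{proof}[Proof of Corollary \ref{CORTEST}]
The slabs whose scale lies in $[2^k,2^{k+1})$ have total width $2^k\veps_k$. Apply Lemma \ref{LEMBLOCK} with $l=2^{k+1}$. Since $2^{-dl}>\delta_k^2$, they permit a translative covering of a cube of side $\theta\veps_k^*$. If $\sum_k\veps_k^d=+\infty$, these cubes have infinite total volume and Lemma \ref{LEMCUBES} applies.

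Assume now that $\sum_k\veps_k^q<+\infty$ with $q<d$. Choose an integer $m\geq0$ such that $2^{-m}\leq d-q$, and consider the profile $H_j=\max(1,2^{-m}j)$. For $k\geq1$, its radii are $\rho_k=2^m\veps_{k+m}$. For $0<\rho\leq1$, we have $\rho^d2^{H_{\nu(\rho)}}\leq2\rho^{d-2^{-m}}\leq2\rho^q$. Hence $(w_n)$ is $d$-thin.

Finally, if $w_n=1/(n(\log\log n)^a)$, then $\Lambda_j$ is comparable to $(\log j)^{-a}$ for large $j$. So $\veps_k$ is comparable to $k^{-a}$. The first case applies when $a\leq1/d$ and the second one when $a>1/d$.
\end{proof}

One might hope that the divergence of $\sum_k\veps_k^d$ is the exact condition. It is not, and this is why nested blocks and general profiles are needed.

\begin{example}
For $k\geq2$ and $2^k\leq j<2^{k+1}$, take $\lceil2^j(k\log^2k)^{-1/d}\rceil$ widths equal to $2^{-j}$. The resulting sequence is $d$-covering although $\sum_k\veps_k^d<+\infty$.
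\end{example}
\begin{proof}
Here $\veps_k^d$ is comparable to $1/(k\log^2k)$. Let $m$ be large and $l=4^m$. The slabs whose scale lies in $(l/2,l]$ have total width at least $cl/\log l\geq2^m$. By Lemma \ref{LEMBLOCK}, they cover a cube of side $\theta$ except for a union $X$ of dyadic cubes of side $\theta2^{-l}$, with $|X|\leq\theta^d\delta_m^2$. For each $k\geq2^{dl}$, the slabs whose scale lies in $[2^k,2^{k+1})$ cover a cube of side $\theta\min(\veps_k^*,2^{-l})\geq c\veps_k$. These cubes have total volume at least $c/l>|X|$, so finitely many of them cover $X$ by Lemma \ref{LEMCUBES}. Thus every tail of the sequence contains a finite family covering a cube of side $\theta$, and we can cover $\RR^d$.
\end{proof}

\subsection{Common hypercyclic vectors}
We end by reading Theorem \ref{THMMAIN} through the correspondence of \cite{Ba16} between coverings and common hypercyclicity. Let $\tau_b$ be the translation $f\mapsto f(\cdot+b)$ on the space $H(\CC)$ of entire functions. Given nonzero vectors $a_n\in\RR^d$, we consider the operators
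$$T_{n,x}=e^{\langle a_n,x\rangle}\tau_{n^2},\qquad n\geq1,\ x\in\RR^d .$$
A common hypercyclic vector is a function $f$ such that $\{T_{n,x}f;\ n\geq1\}$ is dense in $H(\CC)$ for every $x\in\RR^d$. For one real parameter, the relevant condition is the divergence of $\sum_n1/|a_n|$, as in the work of Costakis and Sambarino \cite{CS04}. With three parameters or more, it has to be replaced by the following one.

\begin{corollary}
Let $d\geq3$ and $a_n=u_n/w_n$, where $u_n\in S^{d-1}$ and $w_n\to0$. If $(w_n)$ is not $d$-thin, the common hypercyclic vectors form a residual set, whatever the $u_n$. If $(w_n)$ is $d$-thin, then for almost every $(u_n)$ there is no common hypercyclic vector.
\end{corollary}
\begin{proof}
Let $f$ be a common hypercyclic vector. For every $x$, there is $n$ such that $|e^{\langle a_n,x\rangle}f(n^2)-1|<1/3$. Then $f(n^2)\neq0$ and $\big|\langle a_n,x\rangle+\log|f(n^2)|\big|\leq1/2$. Hence the slabs with directions $u_n$ and widths $w_n$ permit a translative covering of $\RR^d$. The second assertion follows from Theorem \ref{THMMAIN}.

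Assume that $(w_n)$ is not $d$-thin, and write $\|f\|_R=\sup_{|z|\leq R}|f(z)|$. For $E\subset\RR^d$ compact, $g\in H(\CC)$ and $R,\veps>0$, the set
$$\mathcal O=\{f;\ \forall x\in E,\ \exists n,\ \|T_{n,x}f-g\|_R<\veps\}$$
is open, by compactness of $E$. By Baire's theorem, it suffices to show that it is dense. Let $f_0\in H(\CC)$ and $R'>0$. Choose $\delta>0$ such that $(e^\delta-1)\|g\|_R<\veps/2$, and $n_0$ such that the closed disks $\overline D(0,R')$ and $\overline D(n^2,R)$, $n\geq n_0$, are pairwise disjoint. Theorem \ref{THMMAIN} and Lemma \ref{LEMTAIL}, applied to $(2\delta)^{-1}E$, give a finite set $A$ of integers $n\geq n_0$ and real numbers $t_n$ such that every $x\in E$ satisfies $|\langle a_n,x\rangle-t_n|\leq\delta$ for some $n\in A$. By Runge's theorem, there is $f\in H(\CC)$, as close as we wish to $f_0$ on $\overline D(0,R')$, such that $\|e^{t_n}\tau_{n^2}f-g\|_R<e^{-\delta}\veps/2$ for all $n\in A$. This function belongs to $\mathcal O$.
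\end{proof}

\end{document}
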